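\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\seb}{SB}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cores}{cor}

\title{\textsc{Torsion in the Chow groups of Severi-Brauer varieties}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this paper, we determine the values of the index and of the exponent which
force the Chow groups of a Severi-Brauer variety to be torsion-free. The main
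case is that of index equal to exponent, where both $CH^2$ and the graded
Grothendieck group have no torsion. We prove that, if the degree of a division
algebra over a local or global field is prime to the characteristic and
divisible by $8$ or by the square of an odd prime, then arbitrarily large
torsion appears over field extensions preserving index and exponent. We also
show that torsion is present for every algebra of exponent $p$ and index at
least $p^{p+1}$, over every field of characteristic different from $p$.
\end{abstract}

\section{Introduction}

Severi-Brauer varieties are the twisted forms of projective spaces. Their
$K$-theory was computed by Quillen in \cite{quillen}, and their $K$-cohomology
is at the heart of the Merkurjev-Suslin theorem \cite{ms}. Each of their
non-zero Chow groups has rank one, but the torsion subgroups remain poorly
understood.

In codimension $2$ the torsion is governed by Galois cohomology in degree $3$,
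by a theorem of Peyre \cite{peyre}. In \cite{tanania}, Tanania recovers this
description from a spectral sequence which starts with the motivic cohomology
of the \v{C}ech simplicial scheme of the variety. He observes there that the
torsion of $CH^i$ for $i \geq 3$ depends on groups which are not known in
general. Torsion in these higher codimensions is the main concern of this
paper.

The first examples of torsion are due to Merkurjev \cite{merkurjev}. They come
from tensor products of algebras of prime degree which violate a conjecture of
Suslin on reduced norms \cite[Conjecture 24.6]{suslin} (see also \cite{klst}).
Later, Karpenko \cite{karpenko.codim} computed the torsion of $CH^2$ for generic
algebras of given index and exponent, and Baek \cite{baek} studied higher
codimensions for generic algebras. In all these examples the exponent is
smaller than the index.

Algebras whose index equals their exponent behave much better. They include the
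generic algebra of degree $n$ and all algebras over local and global fields.
Karpenko proved in \cite{karpenko.top} that for such algebras the graded group
of the topological filtration on $K_0$ is torsion-free, hence so is $CH^2$. In
\cite{karpenko.gen} he proved that for the generic algebra of degree $n$ the
whole Chow ring is torsion-free. We do not know of any earlier example of
torsion for an algebra with index equal to exponent.

In this paper, we show that such torsion is abundant. Let $A$ be a division
algebra over a local or global field $F$, of degree $n$ prime to the
characteristic. If $n$ is divisible by $8$ or by the square of an odd prime, we
construct finitely generated extensions $K/F$ such that $A_K$ is still a cyclic
division algebra of exponent $n$, while the torsion of $CH^*(\seb(A)_K)$ is as
large as we like. For the other values of $n$ there is no torsion over any
extension, so the condition on $n$ is sharp. The construction works for a wide
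class of ramified algebras. It also disproves the conjecture of Suslin
mentioned above for cyclic algebras with index equal to exponent. The statement
is a counterpart for Chow groups of Suslin's conjecture on the generic
non-triviality of $SK_1$, for which we refer to \cite{merkurjev.sk} and
\cite{sk1}. We do not use these two works.

Our second result is of a different nature, since it needs neither a special
algebra nor a field extension. We prove that $CH^*(\seb(A))$ has $p$-torsion as
soon as $p^{p+1}$ divides $\ind(A)/\ind(A^{\otimes p})$. For instance, this
applies to every algebra of exponent $2$ and index at least $8$, even a product
of quaternion algebras. By contrast, the graded Grothendieck group is
torsion-free for decomposable algebras of exponent $p$ and index $p^2$
\cite{karpenko.top2}. Taken together, the two results show that index $n$ and
exponent $m$ force the Chow groups to be torsion-free if and only if $n$ is
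$1$, $2$ or $4$ times an odd square-free number.

Several of our ingredients are known. The passage from reduced norms to torsion
cycles is due to Suslin and Merkurjev \cite{suslin,merkurjev}. The use of
Hilbert's Theorem 90 over the residue field goes back to Platonov's work on
$SK_1$, and Suslin's conjecture on reduced norms over complete fields was
studied by Hu and Wu \cite{hu.wu}. The idea that non-trivial $R$-equivalence
produces non-trivial torsors is taken from \cite{cthhkps}, although we replace
patching with a translation argument in an algebraic group. The comparison
between index and Euler characteristic through Todd denominators can be found
in \cite{elw}. The new points are the invariant of Section \ref{sec:inv}, the
deformation in Section \ref{sec:ram} which restores the full exponent, and the
Hilbert polynomials of Section \ref{sec:exp}.\\

\textbf{Outline.} Section 2 fixes the notation. In Section 3, we recall how
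reduced norms are related to the Chow groups of a Severi-Brauer variety.
Section 4 introduces an invariant attached to a cyclic extension and to an
algebra of prime degree. Section 5 contains the main result (see Theorem
\ref{main} and Corollary \ref{global}). In Section 6, we find torsion for all
algebras of prime exponent and large index (see Theorem \ref{todd}). Finally,
Section 7 gives the classification by index and exponent (see Theorem
\ref{class}) and says what is left open.

\section{Notation}

The following notation is used in all sections.\\

\begin{tabular}{c|c}
$F$ & field\\
$A$ & central simple $F$-algebra of degree $n \geq 2$, with $n$ invertible in $F$\\
$\alpha$ & class of $A$ in the Brauer group $\Br(F)$\\
$X=\seb(A)$ & Severi-Brauer variety of $A$\\
$G^*K(X)$ & graded group of the topological filtration on $K_0(X)$\\
$T^*(X)$ & kernel of the surjection $CH^*(X) \rightarrow G^*K(X)$\\
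$\Nrd(\beta)$ & group of reduced norms of an algebra in the Brauer class $\beta$\\
$H^3(F)$ & Galois cohomology group $H^3(F,\Q/\Z(2))$\\
$R_{l/k}$ & Weil restriction\\
$p$, $v_p$ & a prime and the $p$-adic valuation\\
$q$ & $p$ if $p$ is odd, and $4$ if $p=2$\\
$M\{p\}$ & $p$-primary torsion subgroup of an abelian group $M$\\
\end{tabular}\\

In characteristic $p$, the $p$-primary part of $H^3$ is defined as in
\cite[Part 2, Appendix A]{gms}. We need this case only for residue fields.

\section{Some general facts about reduced norms}

Recall that $\Nrd(\beta)$ is generated by the norms from the finite extensions
which split $\beta$ (see \cite[Section 2.6]{gs}). Hence, it depends only on the
subgroup of $\Br(F)$ generated by $\beta$, and
$N_{L/F}(\Nrd(\beta_L)) \subset \Nrd(\beta)$ for every finite extension $L/F$.
By the projection formula, $\beta \cup (f)=0$ in $H^3(F)$ for all $f$ in
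$\Nrd(\beta)$.

\begin{dfn}
The Rost kernel $\cR(\alpha)$ is the group of all $f \in F^*$ such that
$\alpha \cup (f)=0$ in $H^3(F)$. The Suslin group $\cS(\alpha)$ is the subgroup
of $\cR(\alpha)$ generated by the groups $\Nrd(i\alpha)^i$ for $i \geq 1$.
\end{dfn}

The terminology is that of \cite{hu.wu}. Suslin's conjecture
\cite[Conjecture 24.6]{suslin} asserted that the two groups coincide. Their
quotient is killed by the exponent of $A$.

By the Riemann-Roch theorem without denominators, $T^i(X)$ is killed by $(i-1)!$
(see \cite[Example 15.3.6]{fulton}). So $T^*(X)$ is a torsion group, and its
$p$-primary part lies in codimensions $i \geq p+1$. The next result is
essentially contained in \cite[Section 1]{merkurjev}.

\begin{prop}\label{bgq}
If $(\cR(\alpha)/\cS(\alpha))\{p\}$ has at least $p^j$ elements, then so does
$T^*(X)\{p\}$.
\end{prop}
\begin{proof}
Let $F_s$ be a separable closure of $F$. We use the following known fact: the
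restriction
$$H^1(X,\mathcal{K}_2) \rightarrow H^1(\mathbb{P}^{n-1}_{F_s},\mathcal{K}_2)=F_s^*$$
is injective with image $\cR(\alpha)$ (see \cite[Section 1]{merkurjev} or
\cite[Theorem 2.1]{peyre}).

Consider the Brown-Gersten-Quillen spectral sequence
$$E_2^{a,-b}=H^a(X,\mathcal{K}_b) \Longrightarrow K_{b-a}(X).$$
No differential arrives at $E_r^{1,-2}$ for $r \geq 2$, so $E_{\infty}^{1,-2}$ is
a subgroup of $\cR(\alpha)$. We check that it lies in $\cS(\alpha)$. By
\cite[Section 8]{quillen}, we have
$K_1(X)=\bigoplus_{i=0}^{n-1}K_1(A^{\otimes i})$, and an element $(\gamma_i)$
restricts to
$$\sum_i \Nrd(\gamma_i) \otimes [\cO(-i)] \in F_s^* \otimes K_0(\mathbb{P}^{n-1}_{F_s}).$$
If $h$ is the class of a hyperplane, then $[\cO(-i)] \equiv 1-ih$ modulo $h^2$.
Thus, when $(\gamma_i)$ is supported in codimension $1$, its class in $F_s^*$ is
$\prod_i \Nrd(\gamma_i)^{-i}$, which belongs to $\cS(\alpha)$.

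It follows that $\cR(\alpha)/\cS(\alpha)$ is a quotient of
$E_2^{1,-2}/E_{\infty}^{1,-2}$. The latter group has a finite filtration whose
quotients are the images of the differentials
$d_r:E_r^{1,-2} \rightarrow E_r^{r+1,-r-1}$. The image of $d_r$ is a subquotient
of $T^{r+1}(X)$. All these groups are torsion, and we conclude by comparing the
orders of the $p$-primary parts.
\end{proof}

We also need to specialise elements of the Suslin group.

\begin{lem}\label{spec}
Let $W$ be a smooth geometrically integral $F$-variety and $f$ an invertible
function on $W$.\\
1) If $f \in \cS(\alpha_{F(W)})$, then $f(w) \in \cS(\alpha_E)$ for every field
extension $E/F$ and every $w \in W(E)$.\\
2) If $W(F)$ is non-empty, then every central division $F$-algebra remains
division over $F(W)$.
\end{lem}
\begin{proof}
If $D$ is a central division algebra over a field $E$, then
$D \otimes E((t))=D((t))$ is again division. Moreover, the leading coefficient
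of $\Nrd(x)$ is the reduced norm of the leading coefficient of $x$. Hence, the
homomorphism $E((t))^* \rightarrow E^*$ given by the leading coefficient maps
$\cS(\alpha_{E((t))})$ into $\cS(\alpha_E)$.

Local parameters of $W_E$ at $w$ embed $F(W)$ in $E((t_1))\cdots((t_d))$, and the
iterated leading coefficient of $f$ is $f(w)$. Both statements follow.
\end{proof}

\section{An invariant for algebras of prime degree}\label{sec:inv}

In this section $k$ is a field of arbitrary characteristic. We fix a cyclic
extension $l/k$ of degree $q$, a generator $\sigma$ of its Galois group, and a
central simple $k$-algebra $B$ of degree $p$ such that $B_l$ is division. In
particular, $k$ is infinite. Let $l_0$ be the fixed field of $\sigma^{q/p}$, so
that $[l:l_0]=p$. For any commutative $k$-algebra $C$, we denote by $N$ the norm
from $l \otimes_k C$ to $C$.

Consider the algebraic group
$$P=R_{l/k}GL_1(B_l) \times R_{l_0/k}\Gm,$$
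the character $\nu(x,t)=N(\Nrd(x)\,t)$ of $P$, and its kernel $H$.

Let $L/k$ be a regular field extension, so that $l \otimes L$ is a field. If
$h=(x,t)$ is in $H(L)$, then by Hilbert's Theorem 90
\begin{equation}\label{h90}
\Nrd(x)\,t=\sigma(v)/v
\end{equation}
for some $v \in (l \otimes L)^*$, unique up to a factor in $L^*$. Such a factor
changes $N(v)$ by a $q$th power, which is a reduced norm of $B_L$.

\begin{dfn}
We denote by $\omega(h)$ the class of $N(v)$ in $L^*/\Nrd(B_L^*)$.
\end{dfn}

Let $\Lambda \subset L(\tau)$ be the ring of rational functions which are regular
at $\tau=0$ and at $\tau=1$. The next lemma is the only place where we need
that $q \neq 2$.

\begin{lem}\label{homotopy}
For every $h \in H(\Lambda)$ we have $\omega(h(0))=\omega(h(1))$.
\end{lem}
\begin{proof}
Write $h=(x,t)$ and solve (\ref{h90}) over $L(\tau)$. After multiplying $v$ by
powers of $\tau$ and $\tau-1$, we may assume that it is a unit at $0$ and at $1$.
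Then $\omega(h(0))$ and $\omega(h(1))$ are the classes of the values of $N(v)$ at
these two points. Factor
$$N(v)=c\prod_Q Q(\tau)^{n_Q},$$
with $c \in L^*$ and $Q$ monic irreducible, different from $\tau$ and $\tau-1$. It
is enough to show that $Q(0)^{n_Q}$ and $Q(1)^{n_Q}$ are reduced norms of $B_L$.

Put $\kappa=L[\tau]/(Q)$. If $\kappa$ splits $B$, we are done, since $Q(0)$ and
$Q(1)$ are norms from $\kappa$. Suppose that $B_{\kappa}$ is division. We claim
that $p$ divides $n_Q$, which suffices because $p$th powers are reduced norms.

The places of $(l \otimes L)(\tau)$ above $Q$ are unramified and have a common
residue degree, which divides $q$. If this degree is not $1$, then $p$ divides
the valuation at $Q$ of any norm. Otherwise, there are $q$ places above $Q$, all
with residue field $\kappa$. Let $\mu$ be one of the corresponding valuations,
and set
$$a_i=\mu(\sigma^i v), \qquad b_i=\mu(\sigma^i t).$$
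Then $n_Q=a_0+\dots+a_{q-1}$. Since $B_{\kappa}$ is division, at each of these
places $x$ is a unit times a power of a uniformizer, so the valuation of
$\Nrd(x)$ is divisible by $p$. Thus, (\ref{h90}) gives
$a_{i+1}-a_i \equiv b_i$ modulo $p$. The sequence $b_i$ has period $q/p$. Setting
$b=b_0+\dots+b_{q/p-1}$, we get $a_{i+q/p} \equiv a_i+b$ for all $i$, and
$$n_Q=\sum_{i=0}^{q/p-1}\sum_{j=0}^{p-1}a_{i+jq/p} \equiv \frac{q}{p}\binom{p}{2}b \pmod p.$$
If $p$ is odd, then $p$ divides $\binom{p}{2}$, while if $p=2$, then $q/p=2$. This
proves the claim.
\end{proof}

\begin{lem}\label{nontriv}
There exist a regular extension $L/k$ and an element $h \in H(L)$ such that
$\omega(h) \neq 1$.
\end{lem}
\begin{proof}
Let $k_1$ be the function field of $R_{l/k}\Gm$ and
$v \in (l \otimes k_1)^*$ its generic point. The equation $\Nrd(x)=\sigma(v)/v$
defines a torsor $Y$ over $k_1$ under the simply connected group
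$R_{l/k}SL_1(B_l)$. Put $L=k_1(Y)$ and $h=(x,1)$, where $x$ is the generic point
of $Y$. Then $\omega(h)$ is the class of $N(v)$.

For a torsor under a simply connected semisimple group, the kernel of the
restriction $H^3(k_1) \rightarrow H^3(k_1(Y))$ is generated by the Rost invariants
of $Y$. For a Weil restriction these invariants are corestrictions, and for
$SL_1(B)$ the invariant of the torsor $\Nrd(x)=c$ is a multiple of $[B] \cup (c)$
(see \cite[Part 2, Section 9 and Theorem 11.5]{gms}). In our case,
$$\cores\big([B_l] \cup (\sigma(v)/v)\big)=[B] \cup (N(\sigma(v)/v))=0,$$
so the restriction $H^3(k_1) \rightarrow H^3(L)$ is injective.

Suppose that $\omega(h)=1$. Then $[B] \cup (N(v))$ vanishes over $L$, hence over
$k_1$. Since $B$ has prime degree, this implies that $N(v)$ is a reduced norm of
$B_{k_1}$, by \cite[Theorem 12.2]{ms} and, in characteristic $p$,
\cite[Th\'eor\`eme 6]{gille}. On the other hand, $N(v)$ is a uniformizer along
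the divisor $N(v)=0$ of the affine space $R_{l/k}\mathbb{A}^1$. The function
field of this divisor is purely transcendental over $l$, so it does not split
$B$. Therefore, all reduced norms have valuation divisible by $p$ along it, and
we have reached a contradiction.
\end{proof}

We now use $\omega$ to produce an element which is both a norm and a reduced
norm, but is not a value of $\nu$. Let
$$G=\{(u,y) \in R_{l/k}\Gm \times GL_1(B) \: : \: N(u)=\Nrd(y)\},$$
and let $f$ be the character $(u,y) \mapsto N(u)$ of $G$. Over an algebraic
closure $G$ is isomorphic to $\Gm^{q-1} \times GL_p$. Hence, $G$ is connected
reductive and $G(k)$ is dense in it.

\begin{prop}\label{core}
Let $k'=k(G)$. Then $f \in k'^*$ does not belong to $\nu(P(k'))$.
\end{prop}
\begin{proof}
Suppose it does. Then there are a dense open subset $U$ of $G$ and a morphism
$\phi:U \rightarrow P$ with $\nu \circ \phi=f$. Fix $g \in U(k)$, and take $L$ and $h$
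as in Lemma \ref{nontriv}. Note that $B_L$ is division, since
$L^*/\Nrd(B_L^*)$ is non-trivial.

If $c$ is a unit of a finite-dimensional $L$-algebra $C$, then $1+\tau(c-1)$ is a
unit of $C \otimes_L \Lambda$ with values $1$ and $c$ at $0$ and $1$. In this way we
find $\pi=(x,t)$ in $P(\Lambda)$ with $\pi(0)=1$ and $\pi(1)=h$. The function
$\nu(\pi) \in \Lambda^*$ takes the value $1$ at both points. We claim that there is
$\gamma=(u,y)$ in $G(\Lambda)$ such that
\begin{equation}\label{loop}
f(\gamma)=\nu(\pi), \qquad \gamma(0)=\gamma(1)=1.
\end{equation}

To define $u$, choose $v \in (l \otimes \Lambda)^*$ such that $v(0)=1$ and $v(1)$
solves (\ref{h90}) for $h$. Then $u=\Nrd(x)\,t\,v/\sigma(v)$ has norm $\nu(\pi)$, and
$u(0)=u(1)=1$.

To define $y$, observe that $\nu(\pi)$ is a reduced norm of $B_{L(\tau)}$. Indeed,
$N(\Nrd(x))$ is one, and $N(t)$ is a $p$th power because $[l:l_0]=p$. Choose
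$y_0 \in B_{L(\tau)}$ with $\Nrd(y_0)=\nu(\pi)$. Since $B_L$ is division and
$\nu(\pi)$ is a unit of $\Lambda$, the element $y_0$ is a unit of $B \otimes \Lambda$.
Its values $y_0(0)$ and $y_0(1)$ have reduced norm $1$, so they are products of
commutators by Wang's theorem for algebras of prime degree (see
\cite[Section 2.8]{gs}). Interpolating the entries of these commutators as
above, we get $z \in (B \otimes \Lambda)^*$ of reduced norm $1$ which agrees with
$y_0$ at $0$ and at $1$. Then $y=y_0z^{-1}$ completes the proof of (\ref{loop}).

The point $\gamma g$ takes the value $g$ at both closed points of
$\mathrm{Spec}(\Lambda)$, so it lies in $U(\Lambda)$. Put
$$\pi'=\phi(\gamma g)\,\phi(g)^{-1} \in P(\Lambda).$$
We have $\pi'(0)=\pi'(1)=1$ and, as $f$ is a character,
$\nu(\pi')=f(\gamma)=\nu(\pi)$. Hence, $\pi\pi'^{-1}$ is an element of $H(\Lambda)$
with values $1$ and $h$ at $0$ and $1$. Lemma \ref{homotopy} gives $\omega(h)=1$,
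against the choice of $h$.
\end{proof}

\section{The case of ramified algebras}\label{sec:ram}

Let $\widehat F$ be the completion of $F$ at a discrete valuation, with
uniformizer $\varpi$ and residue field $\kappa$ of any characteristic. If $A$ is
split by an unramified extension of $\widehat F$, then
$$\alpha_{\widehat F}=(\chi,\varpi)+\beta$$
with $\chi \in H^1(\kappa,\Q/\Z)$ and $\beta \in \Br(\kappa)$. Here we identify
characters and Brauer classes of $\kappa$ with their unramified lifts. If $e$ is
the order of $\chi$ and $\kappa(\chi)$ is the associated cyclic extension, then
\begin{equation}\label{index}
\ind(\alpha_{\widehat F})=e \cdot \ind(\beta_{\kappa(\chi)})
\end{equation}
(see \cite[Section 5]{jw}).

\begin{dfn}
We say that $A$ is well ramified at $p$ if there is a discrete valuation as
above such that $q$ divides $e$ and $pq$ divides $\ind(\alpha_{\widehat F})$.
\end{dfn}

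First, we bring a well ramified algebra to a standard form.

\begin{lem}\label{standard}
Suppose that $A$ is well ramified at $p$. Then there exist $k$, $l$ and $B$ as in
Section \ref{sec:inv}, and a complete discretely valued field $E$ containing
$F$, with uniformizer $s$ and residue field $k'=k(G)$, such that
$$\alpha_E=[(\tilde l/E,\sigma,s)]+[\tilde B],$$
where $\tilde l$ and $\tilde B$ are the unramified lifts of $l \otimes k'$ and
$B_{k'}$.
\end{lem}
\begin{proof}
Put $m=e/q$. Complete $\widehat F(u)$ at the Gauss valuation and adjoin a root
$s$ of $s^m=\varpi/u$. We obtain a complete field $E_0$ with uniformizer $s$ and
residue field $\kappa(u)$, and
$$\alpha_{E_0}=(m\chi,s)+\beta', \qquad \beta'=(\chi,u)+\beta \in \Br(\kappa(u)).$$
The character $m\chi$ defines a cyclic extension $\lambda/\kappa$ of degree $q$, and
$\chi_{\lambda}$ has order $m$. By (\ref{index}), applied over $\lambda((u))$, the
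index of $\beta'_{\lambda(u)}$ is divisible by
$m \cdot \ind(\beta_{\kappa(\chi)})=\ind(\alpha_{\widehat F})/q$, hence by $p$.

Let $k$ be the function field of the variety of right ideals of reduced
dimension $p$ in the division $\kappa(u)$-algebra of class $\beta'$, and put
$l=\lambda \otimes_{\kappa}k$. Passing to the function field of such a variety
replaces the index by its greatest common divisor with $p$ \cite{blanchet}.
Therefore, $\beta'$ has index $p$ both over $k$ and over $l$, and we let $B$ be
the division algebra of class $\beta'_k$. Finally, we take for $E$ a complete
extension of $E_0$ with uniformizer $s$ and residue field $k'$.
\end{proof}

\begin{lem}\label{local}
In the situation of Lemma \ref{standard}, there is an element
$$\tilde f \in \Nrd(\alpha_E-[\tilde B]) \cap \Nrd([\tilde B])$$
such that $\tilde f^a \notin \cS(\alpha_E)$ for every integer $a$ prime to $p$.
\end{lem}
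\begin{proof}
The generic point of $G$ is a solution of $N(u)=\Nrd(y)$ over $k'$. This equation
is smooth, so by Hensel's lemma the solution lifts to units
$\tilde u \in \tilde l$ and $\tilde y \in \tilde B$. Put
$\tilde f=N(\tilde u)=\Nrd(\tilde y)$. It lies in the required intersection, since
$\tilde l$ splits $\alpha_E-[\tilde B]$.

Let $\rho:E^* \rightarrow k'^*$ be the homomorphism which extends the reduction of
units and sends $s$ to $1$. Then $\rho(\tilde f)=f$. We claim that
\begin{equation}\label{residue}
\rho(\cS(\alpha_E)) \subset \nu(P(k')).
\end{equation}
Since $q\alpha_E=0$, the group $\cS(\alpha_E)$ is generated by the groups
$\Nrd(d\alpha_E)^d$ with $d$ dividing $q$.

Suppose that $d=1$. Let $\mathcal{M}$ be the Azumaya order of
$\tilde B \otimes \tilde l$. The algebra
$D=(\tilde l/E,\sigma,s) \otimes \tilde B$ contains the order
$\mathcal{D}=\bigoplus_{i=0}^{q-1}z^i\mathcal{M}$, where $z^q=s$ and conjugation by
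$z$ acts as $\sigma$. The ring $\mathcal{D}/z\mathcal{D}=B \otimes l \otimes k'$ is
division by Lemma \ref{spec}. Every non-zero element of $D$ has the form $z^jx$
with $x \in \mathcal{D}$ of non-zero residue $\bar x$. Left multiplication by $x$
on the free right $\mathcal{M}$-module $\mathcal{D}$ has a matrix which is
triangular modulo $s$, with the conjugates of $\bar x$ under the powers of
$\sigma$ on the diagonal. Hence, $\Nrd_D(x)$ is a unit with residue
$N(\Nrd(\bar x))=\nu(\bar x,1)$. Moreover,
$\Nrd_D(z)=((-1)^{q-1}s)^p=s^p$ is killed by $\rho$.

Suppose now that $p$ divides $d$. Then $d\alpha_E$ is the class of a cyclic algebra
with parameter $s$, associated to the lift of the subfield $l_d$ of $l$ with
$[l:l_d]=d$. The same computation shows that $\rho$ maps its reduced norms to
elements $\pm N_{l_d/k}(t)$ with $t \in (l_d \otimes k')^*$. The minus sign occurs
only if $p=2$. The $d$th power of such an element is $N(t)=\nu(1,t)$, since
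$l_d \subset l_0$. This proves (\ref{residue}).

By Proposition \ref{core}, we get $\tilde f \notin \cS(\alpha_E)$. The statement
follows, because $E^*/\cS(\alpha_E)$ is killed by $q$.
\end{proof}

At this point we have torsion over $E$, but the exponent of $A$ has dropped to
$q$. To recover it, we let the algebra $\tilde B$ vary in a family which also
contains the split algebra.

\begin{thm}\label{main}
Suppose that $A$ is well ramified at $p$, and let $j \geq 1$. Then there is a
finitely generated regular extension $K/F$ such that:\\
1) every central division $F$-algebra remains division over $K$, so that $A_K$
has the same index and exponent as $A$;\\
2) $(\cR(\alpha_K)/\cS(\alpha_K))\{p\}$ has at least $p^j$ elements;\\
3) $\bigoplus_{i \geq p+1}CH^i(X_K)$ contains at least $p^j$ elements of $p$-power
order which vanish in $G^*K(X_K)$.\\
Moreover, there is a regular extension $K/F$ satisfying 1) for which
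$T^*(X_K)\{p\}$ is infinite.
\end{thm}
\begin{proof}
Choose an embedding $PGL_p \subset GL_r$ over $F$ and put $V=GL_r/PGL_p$. This is a
smooth geometrically integral variety with a rational point. It carries an
Azumaya algebra $\mathcal{B}$ of degree $p$, and every central simple algebra of
degree $p$ over an extension $E$ of $F$ is the fiber of $\mathcal{B}$ at some
$E$-point. Consider the group scheme over $V$
$$W=\{(x_1,x_2) \in GL_1(A \otimes \mathcal{B}^{op}) \times_V GL_1(\mathcal{B}) \: : \: \Nrd(x_1)=\Nrd(x_2)\}$$
and the invertible function $\varphi=\Nrd(x_1)=\Nrd(x_2)$ on it. The morphism
$W \rightarrow V$ is smooth with geometrically connected fibers, so $W$ is smooth
and geometrically integral. The identity section gives a point $w_0 \in W(F)$
with $\varphi(w_0)=1$. Lemma \ref{local} gives a point $w_1 \in W(E)$ with
$\varphi(w_1)=\tilde f$. Over $F(W)$ we have
$$\alpha \cup (\varphi)=(\alpha-[\mathcal{B}]) \cup (\Nrd(x_1))+[\mathcal{B}] \cup (\Nrd(x_2))=0.$$

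Let $K$ be the function field of the product $W^j$. Then 1) holds by Lemma
\ref{spec}. The pullbacks $\varphi_1,\dots,\varphi_j$ of $\varphi$ along the
projections belong to $\cR(\alpha_K)$. Suppose that
$\varphi_1^{a_1}\cdots\varphi_j^{a_j}$ lies in $\cS(\alpha_K)$. Evaluate it at the
$E$-point with $w_1$ in the $i$th place and $w_0$ elsewhere. Lemma \ref{spec}
gives $\tilde f^{a_i} \in \cS(\alpha_E)$, so $p$ divides $a_i$. Thus, the finite
subgroup of $\cR(\alpha_K)/\cS(\alpha_K)$ generated by the $\varphi_i$ surjects onto
$(\Z/p)^j$. This proves 2), and 3) follows from Proposition \ref{bgq}.

For the last statement, let $K$ be the union of the fields $F(W^j)$. An element
of $\cS(\alpha_K)$ already lies in the Suslin group over one of these fields.
Hence, 2) holds over $K$ for all $j$, and Proposition \ref{bgq} applies again.
\end{proof}

\begin{cor}\label{global}
Let $F$ be a local or global field and $A$ a division algebra whose degree $n$ is
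divisible by $pq$. Then, for every $j \geq 1$, there is a finitely generated
regular extension $K/F$ such that $A_K$ is a cyclic division algebra of index and
exponent $n$, and $CH^*(X_K)\{p\}$ has at least $p^j$ elements. In addition,
$\cR(\alpha_K) \neq \cS(\alpha_K)$.
\end{cor}
\begin{proof}
By class field theory $A$ is cyclic of exponent $n$, and its index is the least
common multiple of the local indices. Since archimedean indices are at most $2$,
there is a non-archimedean place where the index is divisible by $pq$. Over the
completion we have $\alpha=(\chi,\varpi)$, with $\chi$ unramified of order equal
to the local index. So $A$ is well ramified at $p$, and Theorem \ref{main}
applies.
\end{proof}

The smallest examples are given by any division algebra of degree $8$ or $9$ over
$\Q$. Since $G^*K(X_K)$ is torsion-free by \cite{karpenko.top}, none of the torsion
in Corollary \ref{global} is visible in the Grothendieck group.

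\section{Torsion classes for algebras of small exponent}\label{sec:exp}

In this section we make no ramification assumption and we do not extend the base
field. We suppose that $p$ divides $n$, and we set $r=v_p(\ind(\alpha))$.

Denote by $K_{(d)}$ the submodule of $K_0(X) \otimes \Z_{(p)}$ generated by the
classes $[\cO_Z]$ of the closed subvarieties of dimension at most $d$. Our aim is
to find a class whose Hilbert polynomial has degree $d$, but which is not in
$K_{(d)}$. The obstruction is the following standard bound (cf.\ \cite{elw}).

\begin{lem}\label{euler}
For every $\xi \in K_{(d)}$ we have
$v_p(\chi(X,\xi)) \geq r-\lfloor d/(p-1) \rfloor$.
\end{lem}
\begin{proof}
We argue by induction on $d$, and it suffices to consider $\xi=[\cO_Z]$ with
$\dim Z=d$. By Gabber's theorem \cite[Theorem 2.1]{it}, there is a projective
generically finite morphism $g:Z' \rightarrow Z$ of degree prime to $p$, where $Z'$
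is smooth over a finite extension of $F$. Since
$g_*[\cO_{Z'}] \equiv \deg(g)[\cO_Z]$ modulo $K_{(d-1)}$, it is enough to prove the
bound for the Euler characteristic of $\cO_{Z'}$ over $F$.

By the Riemann-Roch theorem, this number is a rational linear combination of the
Chern numbers of $Z'$. The $p$-part of the denominator of the $d$th Todd
polynomial is $p^{\lfloor d/(p-1) \rfloor}$. The Chern numbers are degrees over $F$
of zero-cycles on $Z'$. As $Z'$ maps to $X$, they are all divisible by
$\ind(\alpha)$, which proves the bound.
\end{proof}

\begin{thm}\label{todd}
Let $a \geq 1$ be an integer such that
$$v_p(\ind(\alpha))-v_p(\ind(p\alpha)) \geq a+v_p(a!).$$
Then both $G^*K(X)\{p\}$ and $CH^*(X)\{p\}$ have at least $p^{v_p(a!)}$ elements. In
particular, $CH^*(X)$ has non-trivial $p$-torsion whenever $p^{p+1}$ divides
$\ind(\alpha)/\ind(p\alpha)$.
\end{thm}
\begin{proof}
Consider the polynomial
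$$\Phi(t)=p^r\binom{(t^{p-1}-1)/p}{a},$$
whose degree is $d=a(p-1)<p^r \leq n$. If $t$ is an integer prime to $p$, then
$\Phi(t) \in p^r\Z$. If $p$ divides $t$, then
\begin{equation}\label{value}
v_p(\Phi(t))=r-a-v_p(a!) \geq v_p(\ind(p\alpha)).
\end{equation}
In both cases $\Phi(t)$ lies in $\ind(t\alpha)\Z_{(p)}$.

The direct sum of $\ind(i\alpha)$ copies of $\cO(i)$ descends from
$\mathbb{P}^{n-1}_{F_s}$ to $X$ \cite[Section 8]{quillen}, and so does $\Omega^i$.
Hence, there is a class $\xi \in K_0(X) \otimes \Z_{(p)}$ which restricts to
$$\sum_{i=0}^{n-1}(-1)^i\Phi(-i)[\Omega^i(i)].$$
For $0 \leq i,j \leq n-1$, Bott's formula gives
$\chi(\Omega^i(i-j))=(-1)^i\delta_{ij}$. So the Hilbert polynomial of $\xi$ agrees
with $\Phi$ at $n$ points, and therefore equals $\Phi$.

Over a finite splitting field, $\xi$ is a combination of linear subspaces of
dimension at most $d$. By transfer, $\xi$ has finite order modulo $K_{(d)}$. On
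the other hand, $\chi(X,\xi)=\Phi(0)$ has valuation $r-a-v_p(a!)$ by (\ref{value}),
while by Lemma \ref{euler} the Euler characteristic has valuation at least $r-a$
on $K_{(d)}$. Thus, the order of $\xi$ modulo $K_{(d)}$ is at least
$p^{v_p(a!)}$.

The torsion subgroup of $(K_0(X) \otimes \Z_{(p)})/K_{(d)}$ has a filtration whose
quotients embed in the torsion subgroups of $K_{(i)}/K_{(i-1)}$ for $i>d$. This
gives the bound for $G^*K(X)\{p\}$. Since $T^*(X)$ is a torsion group,
$CH^*(X)\{p\}$ surjects onto $G^*K(X)\{p\}$. The last statement is the case $a=p$.
\end{proof}

For example, if $A$ has degree $8$, index $8$ and exponent $2$, then
$\Phi(t)=(t-1)(t-3)$. Its constant term is odd, whereas every subvariety of $X$ of
dimension at most $2$ has even Euler characteristic.

\begin{cor}\label{primeexp}
If $A$ has exponent $p$ and index $p^r$ with $r \geq p+1$, then $CH^*(X)$ has
non-trivial torsion. The order of the torsion subgroup is bounded below by a
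function of $p$ and $r$ which tends to infinity with $r$.
\end{cor}
\begin{proof}
Apply Theorem \ref{todd} with the largest $a$ such that $a+v_p(a!) \leq r$.
\end{proof}

\section{The classification by index and exponent}

We first recall the cases where torsion is known to be absent.

\begin{prop}\label{known}
If $\ind(\alpha)$ is divisible neither by $8$ nor by the square of an odd prime,
then $CH^*(X)$ is torsion-free.
\end{prop}
\begin{proof}
Fix a prime $p$. The $p$-primary torsion injects under an extension of degree
prime to $p$, so we may assume that the index is a power of $p$. By
\cite{karpenko.mot}, the motive of $X$ is a sum of Tate twists of the motive of
the Severi-Brauer variety of the underlying division algebra. Hence, we may
assume that $A$ is division of degree $p$ or $4$.

In degree $p$ the group $G^*K(X)$ is torsion-free by \cite{karpenko.top}, and
$T^*(X)\{p\}=0$ because $\dim X<p+1$. In degree $4$ the group $CH^3(X)=CH_0(X)$ is
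torsion-free by \cite[Corollary 7.3]{cm}. The group $CH^2(X)=G^2K(X)$ is
torsion-free by \cite{karpenko.top} in exponent $4$, and by \cite{karpenko.top2}
in exponent $2$ (see also \cite{mackall}).
\end{proof}

\begin{thm}\label{class}
Let $m$ and $n$ be positive integers with the same prime divisors, such that $m$
divides $n$. The following conditions are equivalent:\\
1) $CH^*(\seb(A))$ is torsion-free for every central simple algebra $A$ of index
$n$ and exponent $m$ over a field of characteristic $0$;\\
2) $n$ is divisible neither by $8$ nor by the square of an odd prime.
\end{thm}
\begin{proof}
By Proposition \ref{known}, 2) implies 1). Suppose that 2) fails, i.e.\ that $pq$
divides $n$ for some prime $p$. Write $n=m_1\cdots m_c$, where $m_1=m$ and each
$m_i$ divides $m$. Over $\mathbb{C}(a_1,b_1,\dots,a_c,b_c)$, consider the tensor
product of symbol algebras
$$A=(a_1,b_1)_{m_1} \otimes \dots \otimes (a_c,b_c)_{m_c}.$$
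It has index $n$ and exponent $m$, even over the field of iterated Laurent series.
Its residue character at the $b_1$-adic valuation has order $m$, and the index
over the completion is still $n$.

If $q$ divides $m$, then $A$ is well ramified at $p$, and Theorem \ref{main} gives an
algebra of the same index and exponent for which torsion exists. Otherwise, $p=2$
and $v_2(m)=1$. In this case $\ind(2\alpha)$ is odd and $8$ divides $\ind(\alpha)$,
so Theorem \ref{todd} applies to $A$ itself.
\end{proof}

\begin{rem}
Two questions are not settled here. First, our arguments do not determine the
exact codimension or the structure of the torsion. For the classes of Theorem
\ref{main} we only know that the codimension lies between $p+1$ and $n-2$. Second,
Theorem \ref{main} relies on a valuation at which $A$ is ramified. We do not know
whether its conclusion holds for every algebra of index divisible by $pq$, over an
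arbitrary field.
\end{rem}

\end{document}
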